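\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,booktabs}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\mm}{\mathbf m}
\numberwithin{equation}{section}

\title[Sums of few $k$-th powers]{Sums of few $k$-th powers and diagonal behaviour of smooth Weyl sums}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 11P05; Secondary: 11L15, 11P55, 11D45}
\keywords{Sums of powers, smooth Weyl sums, large values, efficient differencing}

\begin{document}

\begin{abstract}
Let $N_{k,t}(x)$ be the number of integers up to $x$ which are sums of $t$ positive $k$-th powers. It has long been conjectured that $N_{k,t}(x)\gg x^{t/k-\eps}$ for $t\le k$. We prove this whenever $k\ge t^2-t-1$, and in particular for sums of three $k$-th powers for every $k\ge5$. If $k\ge t^2-t$, we lose only a power of $\log x$.

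These bounds come from a mean value theorem: the $2s$-th moment of a smooth Weyl sum of degree $k\ge3$ has square-root cancellation for all real $s\le\frac12(1+\sqrt{4k+5})$.
\end{abstract}
\maketitle

\section{Introduction}
A basic question about an additive form is how many values it takes. When the number of variables does not exceed the degree, one expects that different choices of the variables seldom give the same value, apart from permutations. In this paper we study this question for sums of $k$-th powers. Put
\[
N_{k,t}(x):=\#\{n\le x~:~n=y_1^k+\dots+y_t^k\text{ for some integers }y_1,\dots,y_t\ge1\}.
\]
Trivially $N_{k,t}(x)\le x^{t/k}$, and the conjecture is that for every $\eps>0$,
\begin{equation}\label{eq:conj}
N_{k,t}(x)\gg x^{t/k-\eps}\qquad(1\le t\le k).
\end{equation}
The problem goes back to Hardy and Littlewood \cite{HL}, who used lower bounds for $N_{k,t}(x)$ in Waring's problem. It appears in the collection of Erd\H os and Graham \cite{EG}, where the case $t=3$ is singled out; see also \cite[Problems 323 and 325]{Bl}.

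For $t=2$, the bound \eqref{eq:conj} follows from the divisor bound, and Erd\H os and Mahler \cite{EM} removed the $\eps$. For $t\ge3$ there have been two lines of attack. The first is geometric, and counts integral points on the variety
\begin{equation}\label{eq:equal}
y_1^k+\dots+y_t^k=y_{t+1}^k+\dots+y_{2t}^k
\end{equation}
by the determinant method. It gives even an asymptotic formula for $N_{k,t}(x)$, but only for large $k$. For $t=3$, Browning and Heath-Brown \cite{BHB} treated $k\ge33$, and Salberger later enlarged this range (see e.g.\ \cite{Sa}). As far as we know, the method has not reached any $k\le10$. For general $t$, Salberger and Wooley \cite{SW} require $k\ge(2t-1)^{4t}$.

The second line is analytic. Here one restricts the variables in \eqref{eq:equal} to smooth numbers and uses the efficient differencing method of Vaughan \cite{Va} and Wooley \cite{Wo92}. This works for all $k$, but loses a fixed power of $x$. Wooley \cite{Wo94,Wo95} showed that the loss in the exponent is exponentially small in $k/t^2$, a phenomenon called quasi-diagonal behaviour.

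Our purpose is to show that the loss in the analytic method can be removed altogether when $t$ is at most about $\sqrt k$.

\subsection{Results on sums of powers}
Our main result is the following.

\begin{thm}\label{th:main}
Let $t\ge3$. There is a constant $C=C(k,t)$ such that for every $\eps>0$ and all sufficiently large $x$,
\[
N_{k,t}(x)\gg_{k,t,\eps}
\begin{cases}
x^{t/k-\eps}, & \text{if } k\ge t^2-t-1,\\[2pt]
x^{t/k}(\log x)^{-C}, & \text{if } k\ge t^2-t.
\end{cases}
\]
\end{thm}

Thus \eqref{eq:conj} holds for sums of three $k$-th powers for all $k\ge5$, for sums of four for all $k\ge11$, and for sums of five for all $k\ge19$. Table~\ref{tab} compares this with some earlier results.

\begin{table}[ht]
\centering\small
\begin{tabular}{llll}
\toprule
Reference & $t$ & $k$ & Lower bound for $N_{k,t}(x)$\\
\midrule
\cite{EM} & $2$ & $k\ge3$ & $x^{2/k}$\\
\cite{VW} & $3$ & $k=5$ & $x^{0.572}$\\
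\cite{BHB} & $3$ & $k\ge33$ (later lowered by Salberger) & $x^{3/k}$\\
\cite{SW} & any & $k\ge(2t-1)^{4t}$ & $x^{t/k}$\\
\midrule
Theorem~\ref{th:main} & $3$ & $k=5$ & $x^{3/5-\eps}$\\
Theorem~\ref{th:main} & $\ge3$ & $k\ge t^2-t$ & $x^{t/k}(\log x)^{-C}$\\
\bottomrule
\end{tabular}
\vspace{.4em}
\caption{Lower bounds for the number of sums of $t$ positive $k$-th powers.}\label{tab}
\end{table}

We do not prove \eqref{eq:conj} in full. The range $k<t^2-t-1$ is not covered; for $t=3$ this consists of cubes and fourth powers. We also do not obtain the exact order $x^{t/k}$.

\subsection{Results on Weyl sums}
Let $\mathcal A(P,Z)$ be the set of positive integers up to $P$ with no prime factor exceeding $Z$. The smooth Weyl sum of degree $k$ is
\[
f(\alpha;P,Z):=\sum_{y\in\mathcal A(P,Z)}e(\alpha y^k).
\]
For $k\ge3$ define
\begin{equation}\label{eq:sigma}
\sigma_k:=\tfrac12\bigl(1+\sqrt{4k+5}\bigr),\qquad\text{so that}\qquad \sigma_k^2-\sigma_k=k+1\quad\text{and}\quad 2<\sigma_k<k.
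\end{equation}
For example, $\sigma_3=2.56\ldots$, $\sigma_4=2.79\ldots$ and $\sigma_5=3$. Theorem~\ref{th:main} will be deduced from the next two theorems.

\begin{thm}\label{th:smooth}
Let $k\ge3$, $0<s\le\sigma_k$ and $\eps>0$. There is $\eta_0>0$ such that for $2\le Z\le P^{\eta_0}$,
\[
\int_0^1|f(\alpha;P,Z)|^{2s}\,d\alpha\ll_{k,s,\eps}P^{s+\eps}.
\]
\end{thm}

In the language of \cite{VW,Wo95}, the exponent $\lambda_s=s$ is permissible for all $s\le\sigma_k$. The exponents obtained in those papers exceed $s$ as soon as $s>2$.

Below the endpoint, the factor $P^\eps$ can be removed by controlling the prime factors of the variable at every scale.

\begin{thm}\label{th:logfree}
Let $k\ge3$ and $0<s<\sigma_k$. There is $C=C(k,s)$ such that for all large $P$ there exists a set $\mathcal Y\subseteq[1,P]\cap\Z$ with
\[
|\mathcal Y|\ge P(\log P)^{-C}\qquad\text{and}\qquad\int_0^1\Bigl|\sum_{y\in\mathcal Y}e(\alpha y^k)\Bigr|^{2s}d\alpha\ll_{k,s}P^s.
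\]
\end{thm}

Both theorems concern small moments. For recent progress on Waring's problem itself, where the number of variables is a multiple of $k$, see Davidson \cite{Da}. We use nothing from that work.

\subsection{Outline of the proofs}
Both mean value theorems come from one large value estimate, Theorem~\ref{th:large}. Let $g$ be a Weyl sum of length $Y$ whose variable has factors of any prescribed size, and let $\theta(V)$ be the measure of the set where $|g|^2>VY$. Roughly, the estimate says that $\theta(V)\ll V^{-\sigma_k}$.

Extract a factor $a$ of size $A$ from the variable, so that $g(\alpha)=\sum_a\xi_a\,g_1(a^k\alpha)$, where $g_1$ has length $Y/A$. A large value of $g$ at height $V$ forces large values of $g_1(a^k\alpha)$ at height $V/A$. The latter condition has period $a^{-k}$ in $\alpha$. Hence we may average $|g|^2$ over translates by multiples of $a^{-k}$. This leaves the diagonal term $Y$ and a differenced sum with small mean square. Ignoring small factors, one gets
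\begin{equation}\label{eq:sketch}
V\theta(V)\ll\theta(V/A)+A^{-(k+1)/2}\,\theta(V/A)^{1/2}.
\end{equation}
With $A=V^{1/\sigma}$, the bound $\theta(V)\ll V^{-\sigma}$ reproduces itself precisely when $\sigma^2-\sigma\le k+1$.

The averaging step is Vaughan's efficient differencing \cite{Va}, and its use against a periodic function which is not a trigonometric polynomial is due to Wooley \cite{Wo95}. In those works one value of $A$ is chosen for a whole moment. The differenced term then involves a higher moment of $g_1$, whose excess is inherited by the final bound. Here $A$ is chosen separately for each height $V$, and only truncated fourth moments occur. Dissecting the circle by the size of a Weyl sum is itself a familiar device, see for instance \cite{BW}.

The terms of $g$ which share a large factor with $a$ need separate care. We treat them by a broad--narrow dichotomy, borrowing the idea and the names from Bourgain and Guth \cite{BG}. For Theorem~\ref{th:logfree} it is also important that all losses are small powers of the height rather than of the length. This is where the paucity of equal sums of two $k$-th powers is used.

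The large value estimate is set up in Section~\ref{se:setup} and proved in Section~\ref{se:large}. Theorems~\ref{th:smooth} and~\ref{th:logfree} are proved in Sections~\ref{se:smooth} and~\ref{se:logfree}, and Theorem~\ref{th:main} is deduced in Section~\ref{se:deduce}.

\subsection{An application to unequal exponents}
Since Theorems~\ref{th:smooth} and~\ref{th:logfree} hold for fractional moments, they also apply to sums of unlike powers.

\begin{cor}\label{cor:mixed}
Let $a_1,\dots,a_t\ge1$ and $k_1,\dots,k_t\ge3$ be integers with $\sum_i1/\sigma_{k_i}\le1$, and put $\kappa=\sum_i1/k_i$. For large $x$, the polynomial $a_1y_1^{k_1}+\dots+a_ty_t^{k_t}$ takes $\gg x^{\kappa-\eps}$ values up to $x$ at positive integers. If $\sum_i1/\sigma_{k_i}<1$, it takes $\gg x^\kappa(\log x)^{-C}$ such values, for some constant $C$.
\end{cor}

\section{Notation and preliminaries}
Throughout, $k\ge3$ and $\sigma=\sigma_k$. We write $e(x)=e^{2\pi ix}$, and $\|\cdot\|_q$ is the $L^q$-norm on $[0,1]$. As usual $\mu$ is the M\"obius function, $\omega(n)$ is the number of distinct prime factors of $n$, $\tau_j$ is the $j$-fold divisor function, and $\tau=\tau_2$. Implied constants may depend on $k$, on $\eps$ and on any parameter declared to be fixed. We often use without comment that $\int_0^1F(m\alpha)\,d\alpha=\int_0^1F(\alpha)\,d\alpha$ when $F$ has period $1$ and $m$ is a positive integer.

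\subsection{Sums and differences of two powers}
The only deep result that we quote is the following. It is due to Hooley and Greaves in various cases; for all $k\ge3$ see \cite{SkW} or \cite{Ho}.

\begin{lem}\label{le:paucity}
There is $\delta=\delta(k)\in(0,1)$ such that the equation $y_1^k+y_2^k=y_3^k+y_4^k$ has $O(Y^{2-\delta})$ solutions in integers $1\le y_i\le Y$ with $\{y_1,y_2\}\ne\{y_3,y_4\}$.
\end{lem}

We also need a standard bound for the form
\[
\Phi(z_1,z_2):=z_1^{k-1}+z_1^{k-2}z_2+\dots+z_2^{k-1}.
\]

\begin{lem}\label{le:thue}
Uniformly in $n$, the equation $\Phi(z_1,z_2)=n$ has $O(Y^\eps)$ solutions in integers $1\le z_1,z_2\le Y$.
\end{lem}

\begin{proof}
We may assume that $1\le n\le kY^{k-1}$. Let $\zeta=e(1/k)$, which is not real. The number $z_1-\zeta z_2$ determines $(z_1,z_2)$ and divides $n$ in $\Z[\zeta]$. There are at most $\tau(n)^k$ choices for the ideal it generates. Its conjugates have modulus at most $2Y$, and hence at least $(2Y)^{-k}$. By Dirichlet's unit theorem, an ideal has $O((\log2Y)^k)$ generators with this property.
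\end{proof}

\subsection{From large values to moments}
Splitting dyadically according to the size of $|g|^2/Y$, we have for any bounded measurable $g$, any $Y,V_0\ge1$ and any $s\ge2$,
\begin{equation}\label{eq:layers}
\int_0^1|g|^{2s}\le(V_0Y)^s+\sum_{V=2^iV_0,\ i\ge0}(2VY)^{s-2}\int_{|g|^2>VY}|g|^4.
\end{equation}
Here and below, an integral with a condition attached is taken over the $\alpha\in[0,1]$ satisfying it.

\section{The large value estimate: setting up}\label{se:setup}
In this section and the next, an integer $r\ge1$ and a real number $0<\eta<1$ are fixed. The parameter $W$ is large in terms of $k,r,\eta$, and
\[
R:=W^\eta.
\]
We write $X_1\lesssim X_2$ if $X_1\ll W^\eps X_2$ for every $\eps>0$, with an implied constant depending only on $k,r,\eta,\eps$.

\subsection{Factorable sums}
Let $U_0\ge1$ and $1\le U_1,\dots,U_r\le R$ be real numbers. Let $u_0,\dots,u_r$ be complex sequences of modulus at most $1$, with $u_0$ supported on $[1,U_0]$, and $u_i$ supported on $(U_i/2,U_i]$ for $i\ge1$. Put $Y=U_0U_1\cdots U_r$. We call
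\begin{equation}\label{eq:g}
g(\alpha)=\sum_{n_0,\dots,n_r}u_0(n_0)\cdots u_r(n_r)\,e\bigl(\alpha(n_0\cdots n_r)^k\bigr)=\sum_{y\le Y}c_y\,e(\alpha y^k)
\end{equation}
a \emph{factorable sum of length $Y$}. Clearly $|g|\le Y$. We say that $g$ has \emph{depth $j$} if
\begin{equation}\label{eq:depth}
U_1\cdots U_r\ge W^j\qquad\text{or}\qquad U_0\le R.
\end{equation}
Every factorable sum has depth $0$, and a sum of depth $j$ also has depth $j-1$. A variable can be suppressed by taking $U_i=1$ and $u_i(1)=1$. Note that $Y$ may be arbitrarily large compared with $W$.

\begin{thm}\label{th:large}
Let $J=\lceil2\sigma/\eta\rceil$. If $W$ is sufficiently large in terms of $k,r,\eta$, then every factorable sum $g$ of length $Y$ and depth $J$ satisfies
\[
\int_{|g|^2>VY}|g|^4\le R^{5k}\,Y^2V^{2-\sigma}\qquad(1\le V\le W).
\]
\end{thm}

We prepare for the proof with three lemmas. In each of them $g$ is as in \eqref{eq:g}.

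\subsection{The fourth moment}

\begin{lem}\label{le:fourth}
We have $\sum_y\bigl(|c_y|^2+|c_y|^4\bigr)\lesssim Y$ and $\|g\|_4^4\lesssim Y^2$.
\end{lem}

\begin{proof}
Since $n_1\cdots n_r\le R^r$, we have
\[
|c_y|\le\sum_{b\mid y,\ b\le R^r}\tau_r(b)\lesssim\#\{b\mid y: b\le R^r\}.
\]
The fourth power of the last quantity, summed over $y\le Y$, is at most
\[
\sum_{b_1,\dots,b_4\le R^r}\frac{Y}{\operatorname{lcm}(b_1,\dots,b_4)}\le Y\sum_{l\le R^{4r}}\frac{\tau(l)^4}{l}\lesssim Y.
\]
This gives the first claim. We also have $|c_y|\le\tau_{r+1}(y)\ll Y^\eps$. Hence orthogonality and Lemma~\ref{le:paucity} give
\[
\|g\|_4^4\le2\Bigl(\sum_y|c_y|^2\Bigr)^2+O(Y^{2-\delta/2})\lesssim Y^2.\qedhere
\]
\end{proof}

\subsection{The differenced sum}
Let $d\ge1$ be an integer and let $1\le B\le W$. Denote by $\mathcal T$ the set of triples $(b,z_1,z_2)$ of positive integers with
\[
2^{-r}B<b\le B,\qquad z_1,z_2\le Y/d,\qquad(z_1z_2,b)=1,\qquad z_1\equiv z_2\ (\mathrm{mod}\ b^k),\qquad z_1\ne z_2.
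\]
Define
\begin{equation}\label{eq:D}
D_{d,B}(\beta):=\sum_{(b,z_1,z_2)\in\mathcal T}c_{dz_1}\overline{c_{dz_2}}\;e\Bigl(\beta\,\frac{z_1^k-z_2^k}{b^k}\Bigr).
\end{equation}

\begin{lem}\label{le:diff}
Uniformly in $d$ and $B$, we have $\|D_{d,B}\|_2^2\lesssim Y^2B^{1-k}$.
\end{lem}

\begin{proof}
Given $b$ and one of $z_1,z_2$, there are at most $Y/b^k$ choices for the other. So by Lemma~\ref{le:fourth},
\begin{equation}\label{eq:diag}
\Sigma:=\sum_{\mathcal T}|c_{dz_1}c_{dz_2}|^2\le\sum_{2^{-r}B<b\le B}\frac Y{b^k}\sum_y|c_y|^4\lesssim Y^2B^{1-k}.
\end{equation}
We distinguish two cases, with $\delta$ as in Lemma~\ref{le:paucity}.

First suppose that $Y^{\delta/2}<W^{k+3}$. For a triple in $\mathcal T$ write $z_1-z_2=hb^k$. Its frequency in \eqref{eq:D} is $m=h\,\Phi(z_1,z_2)$, and $0<|m|\le Y^k$. Given $m$, there are $O(Y^\eps)$ choices for $h$, and then $O(Y^\eps)$ choices for $(z_1,z_2)$ by Lemma~\ref{le:thue}. These determine $b$. Since $Y$ is bounded by a fixed power of $W$, each frequency comes from $\lesssim1$ triples. Hence $\|D_{d,B}\|_2^2\lesssim\Sigma$.

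Now suppose that $Y^{\delta/2}\ge W^{k+3}$. If $(b,z_1,z_2)$ and $(b',z_1',z_2')$ have the same frequency, then
\[
(b'z_1)^k+(bz_2')^k=(bz_1')^k+(b'z_2)^k.
\]
If this solution is trivial, then $b'z_1=bz_1'$ and $b'z_2=bz_2'$, because $z_1\ne z_2$. The fractions $z_1/b$ and $z_1'/b'$ are reduced, so the two triples coincide. These pairs contribute $\Sigma$ to $\|D_{d,B}\|_2^2$. For each $(b,b')$, Lemma~\ref{le:paucity} shows that there are $O((BY)^{2-\delta})$ other pairs. As $c_y\ll Y^\eps$, their total contribution is
\[
\ll W^4Y^{2-\delta/2}\le Y^2W^{1-k}\le Y^2B^{1-k}.
\]
In both cases the lemma follows from \eqref{eq:diag}.
\end{proof}

\subsection{Sums over multiples}

\begin{lem}\label{le:multiples}
Suppose that $g$ has depth $j\ge1$, and let $m\le W$ be a positive integer. Then
\[
G_m(\alpha):=\sum_{m\mid y}c_y\,e(\alpha y^k)=\sum_{\substack{\mm=(m_0,\dots,m_r)\\ m_0\cdots m_r=m}}g_\mm(m^k\alpha),
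\]
where each $g_\mm$ is either zero or a factorable sum of length $Y/m$ and depth $j-1$.
\end{lem}

\begin{proof}
Given $n_0,\dots,n_r$, define successively $m_i=\bigl(n_i,\ m/(m_0\cdots m_{i-1})\bigr)$. Then $m_0\cdots m_r=(m,n_0\cdots n_r)$, so this product equals $m$ exactly when $m\mid n_0\cdots n_r$. For fixed $\mm$, the equation defining $m_i$ is a condition on $n_i$ alone. We absorb it into $u_i$ and write $n_i=m_in_i'$. The resulting sum vanishes if some $m_i>U_i$, and otherwise is factorable with parameters $U_i/m_i$. As $m\le W$, condition \eqref{eq:depth} holds for it with $j-1$ in place of $j$.
\end{proof}

\section{Proof of Theorem \ref{th:large}}\label{se:large}
Let $\Gamma_j$ be the least number such that
\begin{equation}\label{eq:Gamma}
\int_{|g|^2>VY}|g|^4\le\Gamma_j\,Y^2V^{2-\sigma}
\end{equation}
for all $1\le V\le W$ and all factorable sums $g$ of depth $j$, of any length $Y$. By Lemma~\ref{le:fourth}, we have $\Gamma_j\le\Gamma_0\le W^\sigma$ for large $W$. The theorem will follow by iterating the next proposition, which is the precise form of \eqref{eq:sketch}.

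\begin{prop}\label{pr:step}
Uniformly for $j\ge1$, we have $\Gamma_j\lesssim R^{-1}\Gamma_{j-1}+R^{4k+1}$.
\end{prop}

To prove it, fix $g$ of length $Y$ and depth $j$, and fix $1\le V\le W$. Write
\[
\Gamma=\Gamma_{j-1},\qquad E=\{\alpha\in[0,1]:|g(\alpha)|^2>VY\}.
\]
If $V\ge Y$, then $E$ is empty. If $V\le R^{2\sigma}$, then $V^{\sigma-2}\le R^{2k+2}$ by \eqref{eq:sigma}, and Lemma~\ref{le:fourth} gives $\int_E|g|^4\lesssim R^{2k+2}Y^2V^{2-\sigma}$, which is acceptable. So we assume that $R^{2\sigma}<V<Y$.

\subsection{Extracting a factor}
Under either alternative in \eqref{eq:depth} we have $U_1\cdots U_r\ge V/R$. Let $l$ be the least index for which $A:=U_1\cdots U_l$ is at least $V^{1/\sigma}R^{-2}$. Since $V^{1/\sigma}R^{-2}>1$ and $U_l\le R$,
\begin{equation}\label{eq:A}
V^{1/\sigma}R^{-2}\le A\le V^{1/\sigma}R^{-1}.
\end{equation}
Let $\xi$ be the Dirichlet convolution of $u_1,\dots,u_l$, and let $g_1$ be obtained from $g$ by suppressing $n_1,\dots,n_l$. Then
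\begin{equation}\label{eq:split}
g(\alpha)=\sum_{2^{-r}A<a\le A}\xi_a\,g_1(a^k\alpha),\qquad\sum_a|\xi_a|\le A,\qquad|\xi_a|\lesssim1.
\end{equation}
The sum $g_1$ does not depend on $a$. It is factorable of length $Y_1:=Y/A$, and it has depth $j-1$ because $A\le W$. Put $V_1:=V/(2A)$, which lies in $[1,W]$, and define
\[
H(\beta):=\begin{cases}|g_1(\beta)|^2,&\text{if }|g_1(\beta)|^2>V_1Y_1,\\0,&\text{otherwise.}\end{cases}
\]
By \eqref{eq:Gamma} applied to $g_1$, and since $H\le H^2/(V_1Y_1)$, we have
\begin{equation}\label{eq:H}
\|H\|_2^2\le\Gamma\,Y_1^2V_1^{2-\sigma},\qquad\|H\|_1\le\Gamma\,Y_1V_1^{1-\sigma}.
\end{equation}

Cauchy's inequality in \eqref{eq:split} gives $|g(\alpha)|^2\le A\sum_a|\xi_a|\,|g_1(a^k\alpha)|^2$. The terms with $|g_1(a^k\alpha)|^2\le V_1Y_1$ contribute at most $A^2V_1Y_1=VY/2$ to the right-hand side. Therefore
\begin{equation}\label{eq:pointwise}
|g(\alpha)|^2\lesssim A\sum_{2^{-r}A<a\le A}H(a^k\alpha)\qquad(\alpha\in E).
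\end{equation}

Put $T:=2\max_{m\le W}\tau_{r+1}(m)^3$, so that $T\lesssim1$. With the notation of Lemma~\ref{le:multiples}, call $\alpha\in E$ \emph{narrow} if
\[
|g_\mm(m^k\alpha)|>|g(\alpha)|/T\qquad\text{for some $\mm$ with }R<m=m_0\cdots m_r\le W,
\]
and \emph{broad} otherwise. Let $E_{\rm n}$ and $E_{\rm b}$ be the sets of narrow and broad points.

\subsection{Upper bound on the narrow set}
Let $\alpha$ be narrow, with $\mm$ as in the definition. For large $W$ we have $T^2\le R<m$, and so
\[
|g_\mm(m^k\alpha)|^2>VY/T^2>V\cdot Y/m.
\]
Thus \eqref{eq:Gamma} applies to $g_\mm$ at the same height $V$. Summing over all $\mm$, we get
\begin{equation}\label{eq:narrow}
\int_{E_{\rm n}}|g|^4\le T^4\sum_{R<m\le W}\tau_{r+1}(m)\,\Gamma\,\frac{Y^2}{m^2}\,V^{2-\sigma}\lesssim R^{-1}\Gamma\,Y^2V^{2-\sigma}.
\end{equation}

\subsection{Upper bound on the broad set}
Let $\alpha$ be broad and let $a\le A$. By M\"obius inversion,
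\[
\sum_{(y,a)>R}c_y\,e(\alpha y^k)=\sum_{\substack{d\mid a\\ d>R}}\ \sum_{\substack{m\mid a\\ d\mid m}}\mu(m/d)\,G_m(\alpha).
\]
By Lemma~\ref{le:multiples}, the right-hand side is a sum of at most $T/2$ terms $\pm g_\mm(m^k\alpha)$ with $R<m\le W$. Hence its modulus is at most $|g(\alpha)|/2$. In the remaining terms of $g$ we have $d=(y,a)\le R$ and $y=dz$ with $(z,a/d)=1$. It follows that
\begin{equation}\label{eq:coprime}
|g(\alpha)|^2\le4\tau(a)\sum_{\substack{d\mid a\\ d\le R}}\Bigl|\sum_{(z,a/d)=1}c_{dz}\,e(\alpha d^kz^k)\Bigr|^2.
\end{equation}
We multiply \eqref{eq:pointwise} by $|g(\alpha)|^2$ and use \eqref{eq:coprime} in the term with index $a$. All terms are now non-negative, so we may extend the integration from $E_{\rm b}$ to $[0,1]$. Writing $a=db$ and replacing $d^k\alpha$ by $\alpha$, we obtain
\begin{equation}\label{eq:broad1}
\int_{E_{\rm b}}|g|^4\lesssim A\sum_{d\le\min(R,A)}\ \sum_{2^{-r}A/d<b\le A/d}I(d,b),
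\end{equation}
where
\[
I(d,b):=\int_0^1H(b^k\alpha)\Bigl|\sum_{(z,b)=1}c_{dz}\,e(\alpha z^k)\Bigr|^2d\alpha.
\]

The kernel of $z\mapsto z^k$ on $(\Z/b^k\Z)^\times$ has order at most $2k^{\omega(b)}\lesssim1$. So we can partition this group into $\lesssim1$ sets $S$, on each of which $z\mapsto z^k$ is injective. By Cauchy's inequality,
\[
I(d,b)\lesssim\sum_S\int_0^1H(b^k\alpha)\Bigl|\sum_{z\bmod b^k\in S}c_{dz}\,e(\alpha z^k)\Bigr|^2d\alpha.
\]
For $n\in\Z$, the integral $\int_0^1H(b^k\alpha)e(n\alpha)\,d\alpha$ vanishes unless $b^k\mid n$, and then it equals $\int_0^1H(\beta)e(\beta n/b^k)\,d\beta$. Thus, on opening the square, only the pairs with $z_1\equiv z_2\pmod{b^k}$ survive. We sum over $b$, separate the terms $z_1=z_2$ and recall \eqref{eq:D}. Using Lemmas~\ref{le:fourth} and~\ref{le:diff}, we find
\begin{align*}
\sum_bI(d,b)&\lesssim\frac Ad\,\|H\|_1\sum_y|c_y|^2+\Bigl|\int_0^1H(\beta)D_{d,A/d}(\beta)\,d\beta\Bigr|\\
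&\lesssim\frac{AY}d\,\|H\|_1+Y\Bigl(\frac Ad\Bigr)^{(1-k)/2}\|H\|_2.
\end{align*}
Inserting this in \eqref{eq:broad1} gives
\[
\int_{E_{\rm b}}|g|^4\lesssim A^2Y\|H\|_1+R^{(k+1)/2}A^{(3-k)/2}Y\|H\|_2.
\]
Now apply \eqref{eq:H}, with $Y_1=Y/A$ and $V_1=V/(2A)$. We get
\[
\int_{E_{\rm b}}|g|^4\lesssim Y^2V^{2-\sigma}\Bigl(\Gamma\,\frac{A^\sigma}V+\Gamma^{1/2}R^{(k+1)/2}\Bigl(\frac{V^{\sigma-2}}{A^{k+1-\sigma}}\Bigr)^{1/2}\Bigr).
\]
The upper bound in \eqref{eq:A} gives $A^\sigma/V\le R^{-1}$. By \eqref{eq:sigma} we have $k+1-\sigma=\sigma(\sigma-2)$, so the lower bound in \eqref{eq:A} gives
\[
V^{\sigma-2}A^{-(k+1-\sigma)}\le R^{2(k+1-\sigma)}\le R^{2k-2}.
\]
Consequently,
\begin{equation}\label{eq:broad}
\int_{E_{\rm b}}|g|^4\lesssim\bigl(R^{-1}\Gamma+R^{2k}\Gamma^{1/2}\bigr)Y^2V^{2-\sigma}.
\end{equation}

\subsection{Conclusion of the proof}
Since $R^{2k}\Gamma^{1/2}\le R^{-1}\Gamma+R^{4k+1}$, Proposition~\ref{pr:step} follows from \eqref{eq:narrow} and \eqref{eq:broad}.

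As $R$ is a fixed power of $W$, the proposition shows that for large $W$,
\[
\Gamma_j\le R^{-1/2}\Gamma_{j-1}+R^{4k+2}\qquad(j\ge1).
\]
We iterate this $J$ times. Since $R^{J/2}\ge W^\sigma\ge\Gamma_0$, we obtain $\Gamma_J\le1+2R^{4k+2}\le R^{5k}$. This proves Theorem~\ref{th:large}.\qed

\section{Proof of Theorem \ref{th:smooth}}\label{se:smooth}
By H\"older's inequality it is enough to treat $s=\sigma$, and we may assume that $P$ is large. Fix $0<\eta<1/4$, and put
\[
\eta_0=\eta^2,\qquad r=\lceil2/\eta\rceil,\qquad W=2^{r+1}P,\qquad R=W^\eta,\qquad M=P^{\eta/2}.
\]
We will express $f$ as an average of factorable sums.

Let $y\in\mathcal A(P,Z)$, and list its prime factors in non-decreasing order with multiplicity. Starting from the left, repeatedly cut off the shortest block whose product exceeds $M$. This writes $y=n_1\cdots n_j\,n_0$ with $0\le j\le2/\eta$ and a remainder $n_0\le M$. Let $\pi_i\le Z$ be the largest prime factor of $n_i$ for $1\le i\le j$, and put $\pi_0=2$. Once $j$ and $\pi_1,\dots,\pi_j$ are given, this decomposition is characterised by the following conditions.
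\begin{enumerate}
\item[(i)] For $1\le i\le j$, we have $M<n_i\le\pi_iM$ and $\pi_i\mid n_i$, and all prime factors of $n_i$ lie in $[\pi_{i-1},\pi_i]$.
\item[(ii)] We have $n_0\le M$, and all prime factors of $n_0$ lie in $[\pi_j,Z]$.
\item[(iii)] We have $n_0n_1\cdots n_j\le P$.
\end{enumerate}
We further place each $n_i$, including $n_0$, in a range $(U_i/2,U_i]$ with $U_i$ a power of $2$, and discard the choices which do not occur. Then $U_i\le2MZ\le R$ for all $i$, and $Y=U_0\cdots U_j\le W$. The number of choices of $j$, the $\pi_i$ and the $U_i$ is
\[
\ll Z^{2/\eta}(\log P)^{r+1}\ll P^{3\eta}.
\]

Only (iii) links the variables. Let $w$ be the trapezoidal function which equals $1$ on $[0,\log\lfloor P\rfloor]$ and falls linearly to $0$ on each side over a length $\log(1+1/\lfloor P\rfloor)$. For a positive integer $y$, the value $w(\log y)$ is $1$ if $y\le P$ and $0$ otherwise. By Fourier inversion,
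\[
w(\log y)=\int_\R\widehat w(v)\,y^{iv}\,dv,\qquad\widehat w(v)\ll\min\bigl(\log P,\ |v|^{-1},\ Pv^{-2}\bigr).
\]
In particular $\int_\R|\widehat w|\ll\log P$. We absorb the factors $n_i^{iv}$ into the coefficients $u_i$. Minkowski's inequality then gives
\begin{equation}\label{eq:mink}
\|f(\cdot\,;P,Z)\|_{2\sigma}\ll P^{3\eta}(\log P)\sup_g\|g\|_{2\sigma},
\end{equation}
where $g$ runs over the factorable sums with $U_0\le R$ and length $Y\le W$.

Such a sum has depth $J$. Since $|g|\le Y$, only heights $V<Y\le W$ contribute to \eqref{eq:layers}. Taking $V_0=1$ there and using Theorem~\ref{th:large}, we get
\[
\int_0^1|g|^{2\sigma}\ll R^{5k}Y^\sigma\log W.
\]
With \eqref{eq:mink} and $\sigma<k$, this gives $\int_0^1|f|^{2\sigma}\ll P^{\sigma+12k\eta}$. The theorem follows on taking $\eta\le\eps/(12k)$.\qed

\section{Proof of Theorem \ref{th:logfree}}\label{se:logfree}
We may assume that $2\le s<\sigma$ and that $P$ is a power of $2$. Fix $\eta>0$ with $6k\eta<\sigma-s$, and put
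\[
J=\lceil2\sigma/\eta\rceil,\qquad\gamma=\frac\eta{40J},\qquad\rho=1+\gamma.
\]
Fix an integer $r\ge2/\gamma$ with $\rho^{r-1}\ge1/\gamma$. For a prime $p$, let $\langle p\rangle$ denote the least power of $2$ which is at least $p$.

\subsection{Construction of the set}
Let $\mathcal P_l$ be the set of primes with $\rho^l<\log p\le\rho^{l+1}$. By Mertens' theorem, there is a fixed $l_0\ge1$ such that $\sum_{p\in\mathcal P_l}1/p\ge\gamma/2$ for all $l\ge l_0$. Let $L$ be the largest integer with
\begin{equation}\label{eq:L}
\rho^{L+2}\le\gamma(1-3\gamma)\log P.
\end{equation}
Then $L\asymp\log\log P$ and $\rho^L\ge\frac\gamma2\log P$. Define
\[
\mathcal Y:=\Bigl\{\,q\prod_{l=l_0}^Lp_l~:~p_l\in\mathcal P_l,\quad q\text{ prime},\quad\langle q\rangle\prod_{l=l_0}^L\langle p_l\rangle=P\Bigr\}\subseteq[1,P].
\]
For any choice of $p_l\in\mathcal P_l$, summing a geometric series gives
\[
\frac{\rho^{L+1}-\rho^{l_0}}\gamma\le\log\prod_l\langle p_l\rangle\le\frac{\rho^{L+2}}\gamma+L.
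\]
By the choice of $L$ and the inequality $\rho^{-2}\ge1-2\gamma$, the product lies between $P^{1-5\gamma}$ and $P^{1-2\gamma}$ for large $P$. Hence
\begin{equation}\label{eq:q}
P^{2\gamma}\le\langle q\rangle\le P^{5\gamma}.
\end{equation}
Every $p_l$ is at most $P^\gamma$, which is less than $q$. So each element of $\mathcal Y$ has exactly one representation in the above form. Counting the primes $q$, we obtain
\[
|\mathcal Y|\gg\frac P{\log P}\prod_{l=l_0}^L\ \sum_{p\in\mathcal P_l}\frac1{\langle p\rangle}\ge\frac P{\log P}\Bigl(\frac\gamma4\Bigr)^L.
\]
Thus $|\mathcal Y|\ge P(\log P)^{-C}$ for a suitable $C$.

\subsection{Factorisation at every height}
Put $F(\alpha)=\sum_{y\in\mathcal Y}e(\alpha y^k)$.

\begin{lem}\label{le:every}
There is $W_0$, independent of $P$, with the following property. For every $W\ge W_0$ and $R=W^\eta$, the function $F$ is a sum of at most $K:=(2\log W)^r$ factorable sums of length $P$ and depth $J$.
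\end{lem}

\begin{proof}
We will select at most $r$ of the prime variables $q,p_{l_0},\dots,p_L$, in such a way that $\langle p\rangle\le R$ for each selected variable $p$. Fix the values $U_1,U_2,\dots$ of $\langle p\rangle$ for the selected variables. At most $K$ choices occur. Let $u_i$ be the indicator function of the primes allowed for the $i$-th selected variable which have $\langle p\rangle=U_i$. Put $U_0=P/(U_1U_2\cdots)$. Let $u_0$ be the indicator function of the products of the unselected variables for which the product of the numbers $\langle p\rangle$ is $U_0$. Suppressing any unused variables, we get a decomposition of $F$ into at most $K$ factorable sums of length $P$. It remains to make the selection so that \eqref{eq:depth} holds with $j=J$.

Suppose that $R\ge P^{5\gamma}$. We select $q$ and the $p_l$ with $L-r+2\le l\le L$. By \eqref{eq:q}, these have $\langle p\rangle\le R$. By \eqref{eq:L} and the choice of $r$,
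\[
\log U_0\le\frac{\rho^{L-r+3}}\gamma+L\le\rho^{1-r}\log P+L\le2\gamma\log P.
\]
So $U_0\le R$.

Suppose instead that $R<P^{5\gamma}$. We select the $p_l$ with $\frac1{20}\log R\le\rho^l\le\frac1{10}\log R$. These indices satisfy $l\ge l_0$ if $W_0$ is large, and $l\le L$ because $\frac1{10}\log R<\frac\gamma2\log P\le\rho^L$. Their number is within $1$ of $\log2/\log\rho$, and hence lies between $1/(2\gamma)$ and $2/\gamma\le r$. Each of them has $R^{1/20}\le\langle p_l\rangle\le R$. Therefore $U_1U_2\cdots\ge R^{1/(40\gamma)}=W^J$.
\end{proof}

\subsection{Conclusion of the proof}
Enlarge $W_0$ so that Theorem~\ref{th:large} applies, and $K^2\le W$, for all $W\ge W_0$. If $|F(\alpha)|^2>WP$, then one of the sums $g$ in Lemma~\ref{le:every} has $|g(\alpha)|\ge|F(\alpha)|/K$, and so $|g(\alpha)|^2>(W/K^2)P$. Theorem~\ref{th:large} with $V=W/K^2$ now gives
\[
\int_{|F|^2>WP}|F|^4\le K^5\,W^{5k\eta}P^2\Bigl(\frac W{K^2}\Bigr)^{2-\sigma}\ll P^2\,W^{2-\sigma+6k\eta}\qquad(W\ge W_0).
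\]
By \eqref{eq:layers} with $V_0=W_0$, and since $s-\sigma+6k\eta<0$, we conclude that
\[
\int_0^1|F|^{2s}\ll P^s+P^s\sum_{i\ge0}(2^iW_0)^{s-\sigma+6k\eta}\ll P^s.
\]
This proves Theorem~\ref{th:logfree}.\qed

\section{Deduction of Corollary \ref{cor:mixed} and Theorem \ref{th:main}}\label{se:deduce}

\subsection{Proof of Corollary \ref{cor:mixed}}
Put $\vartheta=\sum_i1/\sigma_{k_i}\le1$ and $s_i=\vartheta\sigma_{k_i}$, so that $s_i\le\sigma_{k_i}$ and $\sum_i1/s_i=1$. Let $P_i=(x/(ta_i))^{1/k_i}$, so that $\prod_iP_i\asymp x^\kappa$. Given non-empty sets of integers $\mathcal Y_i\subseteq[1,P_i]$, put $F_i(\alpha)=\sum_{y\in\mathcal Y_i}e(\alpha y^{k_i})$. Let $\nu(n)$ be the number of representations $n=\sum_ia_iy_i^{k_i}$ with $y_i\in\mathcal Y_i$. Then $\nu$ is supported on $[1,x]$. By orthogonality and H\"older's inequality,
\[
\sum_n\nu(n)^2=\int_0^1\prod_i|F_i(a_i\alpha)|^2\,d\alpha\le\prod_i\|F_i\|_{2s_i}^2.
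\]
Cauchy's inequality therefore gives
\begin{equation}\label{eq:CS}
\#\{n\le x:\nu(n)>0\}\ge\prod_i\frac{|\mathcal Y_i|^2}{\|F_i\|_{2s_i}^2}.
\end{equation}

First take $\mathcal Y_i=\mathcal A(P_i,P_i^{\eta_0})$ with $\eta_0$ small in terms of $\eps$ and the $k_i$. Then $|\mathcal Y_i|\gg P_i$ by Dickman's theorem. By Theorem~\ref{th:smooth}, the $i$-th factor in \eqref{eq:CS} is $\gg P_i^{1-\eps}$. This proves the first assertion.

If $\vartheta<1$, then $s_i<\sigma_{k_i}$, and we take for $\mathcal Y_i$ the set given by Theorem~\ref{th:logfree}. The $i$-th factor in \eqref{eq:CS} is then $\gg P_i(\log x)^{-2C(k_i,s_i)}$. This proves the second assertion.\qed

\subsection{Proof of Theorem \ref{th:main}}
Apply Corollary~\ref{cor:mixed} with all $a_i=1$ and all $k_i=k$. By \eqref{eq:sigma}, the condition $t\le\sigma_k$ is equivalent to $k\ge t^2-t-1$, and $t<\sigma_k$ is equivalent to $k\ge t^2-t$.\qed

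\begin{thebibliography}{BHB04}

\bibitem[Blo]{Bl} T.~F. Bloom, \emph{Erd\H os problems}, \url{https://www.erdosproblems.com}.

\bibitem[BG11]{BG} J.~Bourgain and L.~Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. \textbf{21} (2011), 1239--1295.

\bibitem[BHB04]{BHB} T.~D. Browning and D.~R. Heath-Brown, \emph{Equal sums of three powers}, Invent. Math. \textbf{157} (2004), 553--573.

\bibitem[BW23]{BW} J.~Br\"udern and T.~D. Wooley, \emph{On Waring's problem for larger powers}, J. Reine Angew. Math. \textbf{805} (2023), 115--142.

\bibitem[Dav26]{Da} M.~Davidson, \emph{Linear bounds and restricted moments in Waring's problem}, preprint (2026), arXiv:2611.38306.

\bibitem[EG80]{EG} P.~Erd\H os and R.~L. Graham, \emph{Old and new problems and results in combinatorial number theory}, Monogr. Enseign. Math. \textbf{28}, Geneva, 1980.

\bibitem[EM38]{EM} P.~Erd\H os and K.~Mahler, \emph{On the number of integers which can be represented by a binary form}, J. London Math. Soc. \textbf{13} (1938), 134--139.

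\bibitem[HL25]{HL} G.~H. Hardy and J.~E. Littlewood, \emph{Some problems of `Partitio Numerorum' (VI): Further researches in Waring's problem}, Math. Z. \textbf{23} (1925), 1--37.

\bibitem[Hoo96]{Ho} C.~Hooley, \emph{On another sieve method and the numbers that are a sum of two $h$th powers. II}, J. Reine Angew. Math. \textbf{475} (1996), 55--75.

\bibitem[Sal05]{Sa} P.~Salberger, \emph{Counting rational points on hypersurfaces of low dimension}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{38} (2005), 93--115.

\bibitem[SW10]{SW} P.~Salberger and T.~D. Wooley, \emph{Rational points on complete intersections of higher degree, and mean values of Weyl sums}, J. London Math. Soc. (2) \textbf{82} (2010), 317--342.

\bibitem[SkW95]{SkW} C.~M. Skinner and T.~D. Wooley, \emph{Sums of two $k$th powers}, J. Reine Angew. Math. \textbf{462} (1995), 57--68.

\bibitem[Vau89]{Va} R.~C. Vaughan, \emph{A new iterative method in Waring's problem}, Acta Math. \textbf{162} (1989), 1--71.

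\bibitem[VW95]{VW} R.~C. Vaughan and T.~D. Wooley, \emph{Further improvements in Waring's problem}, Acta Math. \textbf{174} (1995), 147--240.

\bibitem[Woo92]{Wo92} T.~D. Wooley, \emph{Large improvements in Waring's problem}, Ann. of Math. (2) \textbf{135} (1992), 131--164.

\bibitem[Woo94]{Wo94} T.~D. Wooley, \emph{Quasi-diagonal behaviour in certain mean value theorems of additive number theory}, J. Amer. Math. Soc. \textbf{7} (1994), 221--245.

\bibitem[Woo95]{Wo95} T.~D. Wooley, \emph{Breaking classical convexity in Waring's problem: sums of cubes and quasi-diagonal behaviour}, Invent. Math. \textbf{122} (1995), 421--451.

\end{thebibliography}
\end{document}
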